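\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\sfK}{\mathsf{K}}

\title{Gapless easy-plane phases of XXZ chains with integer spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ground state of the nearest-neighbour spin-$S$ XXZ chain with anisotropy $-1<\Delta<1$. For half-odd-integer $S$, the Lieb--Schultz--Mattis theorem forces the spectral gap to close. For integer $S$ there is no such obstruction, and the existence of the gapless ``XY phase'' in Haldane's 1983 phase diagram has remained open. Our main result is that this phase exists for every spin, including $S=1$: the chain is gapless for all $\Delta$ in an interval next to the ferromagnetic point $-1$. It is also gapless at any fixed $\Delta\in(-1,1)$ once $S$ is large enough. In both cases, the gap on a ring of length $L$ is $O(\log L/L)$, and the transverse imaginary-time autocorrelation obeys a power-law lower bound. The proof represents the chain by a random binary linear code and combines planar duality with a comparison of pivotal probabilities.
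\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background and main results}

The XXZ chain is the basic model of a one-dimensional quantum magnet with a continuous symmetry. For a spin $S\in\{\frac12,1,\frac32,\dots\}$ and an even length $L$, its Hamiltonian is
\begin{equation}\label{eq:H}
H=\sum_{j\in\bbZ/L\bbZ}\big(S^x_jS^x_{j+1}+S^y_jS^y_{j+1}+\Delta S^z_jS^z_{j+1}\big).
\end{equation}
Haldane~\cite{Hal} predicted that its phase diagram depends on whether $S$ is an integer. For integer $S$, the chain should be gapped around the Heisenberg point $\Delta=1$. Between this gapped phase and the ferromagnetic point $\Delta=-1$ there should be a gapless \emph{XY phase} with power-law correlations, which fills the whole range $(-1,1)$ as $S\to\infty$. This paper is about the second half of the prediction.

Let $E_0\le E_1\le\dots$ be the eigenvalues of $H$, with multiplicity, and let $\langle\cdot\rangle$ be the normalized trace over the ground states. We study the gap and the transverse autocorrelation,
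\[
\gamma_L=E_1-E_0\qquad\text{and}\qquad A_L(t)=\langle S^x_0e^{-t(H-E_0)}S^x_0\rangle .
\]

\begin{theorem}\label{thm:main}
For each $\Delta\in(-1,1)$ there is $S_0(\Delta)<\infty$, and for each spin $S$ there is $\Delta_0(S)>-1$, such that the following holds. Suppose that
\[
\mathrm{(A)}\quad S\ge S_0(\Delta)\qquad\text{or}\qquad\mathrm{(B)}\quad -1<\Delta\le\Delta_0(S).
\]
Then there exist $c,C>0$, depending on $S$ and $\Delta$, such that for all even $L\ge4$,
\[
\gamma_L\le C\,\frac{\log L}{L}\qquad\text{and}\qquad
A_L(t)\ge\frac{c}{t^2\log t}\quad\text{for }2\le t\le\frac{cL}{\sqrt{\log L}} .
\]
\end{theorem}

Case (B) includes the spin-one chain, and case (A) includes the XY chain $\Delta=0$ of large integer spin. The second bound passes to infinite volume.

\begin{corollary}\label{cor:inf}
Under \emph{(A)} or \emph{(B)}, no weak-$*$ limit point of the states $\langle\cdot\rangle$, as $L\to\infty$, is a locally unique gapped ground state. That is, zero is not a simple isolated eigenvalue of its GNS Hamiltonian.
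\end{corollary}

We do not locate the end of the XY phase. For $S=1$ it is expected to be $\Delta=0$~\cite{KNO}, which our estimates do not reach. The exponent $2$ is not the predicted one, and our correlation bounds are in time or space-time rather than at equal times.

\paragraph{Related literature}

The closest rigorous result is the theorem of Lieb, Schultz and Mattis~\cite{LSM}, extended by Affleck and Lieb~\cite{AL}, which gives $\gamma_L\le C/L$ for half-odd-integer $S$. It says nothing for integer $S$. For $S=\frac12$ the chain is integrable and much more is known; see~\cite{Ryan} for a recent probabilistic treatment and references.

For integer $S$, rigorous work has concerned gapped phases: the AKLT chain~\cite{AKLT}, perturbative regimes~\cite{KT}, the topological index~\cite{Tas}, and the recent computer-assisted proof of the Haldane gap at $S=1$, $\Delta=1$~\cite{OAI}. The evidence for the XY phase comes from field theory~\cite{Hal,Sch} and numerics~\cite{KNO}. We know of no earlier proof that~\eqref{eq:H} is gapless for any integer $S$ and any $\Delta\in(-1,1)$.

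The classical analogue of Theorem~\ref{thm:main} is the existence of a Berezinskii--Kosterlitz--Thouless phase in the planar rotator model, due to Fr\"ohlich and Spencer~\cite{FS}. A newer proof~\cite{vEL} goes via Lammers' delocalization theorem for height functions~\cite{Lam}. These proofs use a positive measure on angles or Ginibre's inequality, and we use neither.

\paragraph{Main ideas and novelties}

We split each spin into $2S$ spins $\frac12$ and expand $e^{-\beta H}$ in a Poisson process of links, as in the loop models of~\cite{Toth,AN,Uel}. Our links include projections that favour alignment along the $x$ or the $y$ axis. A link configuration then defines a linear code rather than a collection of loops. The $x$ and $y$ correlations become probabilities of two equivalence relations.

The aim is to show that one of the two relations must cross a large rhombus. This is the strategy of Patrascioiu and Seiler~\cite{PS} and Aizenman~\cite{Aiz} for rotators in which vortices are forbidden, and a similar planar duality is central in~\cite{Lam,GL}. Here the duality is not exact. We show that a block containing of order $n$ spins $\frac12$ transmits one of the relations except with probability $e^{-cn}$, whatever happens outside the block. On the other hand, it can be made to transmit \emph{both} relations, along thin wires, at a cost $e^{-o(n)}$. Such blocks more than compensate for the defects, by a pivotal comparison in the spirit of Aizenman and Grimmett~\cite{AG}.

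The block estimate rests on counting redundant constraints of the code (Lemma~\ref{lem:red}), followed by sprinkling. In case (A), the $n$ spins sit at a single site. In case (B), they occupy a long interval and are mixed by fast exchanges, which we control by a version of the two-block estimate of hydrodynamic limits~\cite{GPV,KOV}.

\part{General properties of the link model}

In this part, $S$ and $\Delta\in(-1,1)$ are arbitrary.

\section{The link model}

\subsection{Links and solutions}

Rotate the odd spins by $\pi$ around the $z$ axis. This changes the signs of the first two terms in~\eqref{eq:H} and affects neither $\gamma_L$ nor $A_L$. For the rotated Hamiltonian, set
\[
G(j,t)=\langle S^x_0e^{-t(H-E_0)}S^x_j\rangle,\qquad t\ge0.
\]
Let $q=2S$ and write $S_j=\frac12\sum_{a=1}^q\sigma_{j,a}$ in terms of Pauli matrices. This enlarges the Hilbert space but does not change $G$. Indeed, by the Perron--Frobenius theorem in the $z$ basis, the lowest state of each total magnetization is unique and positive. It is thus symmetric in the labels $a$ at each site, so it lies in the original space.

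We call $(j,a)$ a \emph{strand}. For two strands at neighbouring sites, let
\[
P^x=\tfrac12(1+\sigma^x\otimes\sigma^x),\qquad P^y=\tfrac12(1+\sigma^y\otimes\sigma^y),
\]
and let $T$ be the transposition of the two spins. Note that
\[
\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y+\sigma^z\otimes\sigma^z=2T-1,\qquad
\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y-\sigma^z\otimes\sigma^z=4P^xP^y-1.
\]
Hence, up to an additive constant and a positive factor, both of which we drop,
\[
H=-\frac1q\sum_{\text{pairs}}(P^x+P^y+\nu U),\qquad
(U,\nu)=\begin{cases}\big(T,\ \frac{|\Delta|}{1-|\Delta|}\big),&\Delta\le0,\\[2pt]
\big(P^xP^y,\ \frac{2\Delta}{1-\Delta}\big),&\Delta>0.\end{cases}
\]

A \emph{point} is a strand together with a time in $\bbR/\beta\bbZ$. Let $\bbQ$ be the law of a Poisson process $\omega$ of \emph{links}, in which each pair of strands at neighbouring sites receives \emph{$x$-links} at rate $1/q$, \emph{$y$-links} at rate $1/q$, and \emph{$U$-links} at rate $\nu/q$. We call $x$ and $y$ \emph{colours}. The $U$-links are called \emph{swaps} if $\Delta\le0$ and \emph{double links} if $\Delta>0$. The \emph{mass} $|D|$ of a set $D$ of possible links is its Poisson intensity.

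Let $W(\omega)$ be the trace of the time-ordered product of the operators $P^x,P^y,U$ of the links. Choose a basis in which $\sigma^x$ is diagonal and $\sigma^y$ exchanges the two basis vectors. A \emph{solution} assigns a sign to each point, is constant on each strand between links, and obeys the following rules, where $(s,s')$ are the signs just before a link and $(r,r')$ those just after it:
\[
\begin{array}{llll}
x\text{-link:}& s=s'=r=r'; \qquad& \text{swap:}& r=s',\ r'=s;\\
y\text{-link:}& ss'=rr'; & \text{double link:}& s=s',\ r=r'.
\end{array}
\]
The solutions form a vector space $V(\omega)$ over $\mathbb F_2$, written multiplicatively, and
\[
W(\omega)=2^{-\#\{y\text{-links and double links}\}}\,|V(\omega)|>0 .
\]
Let $\bbP$ be the probability measure with $d\bbP/d\bbQ$ proportional to $W$. Conjugating by the rotation that exchanges $\sigma^x$ and $\sigma^y$ shows that $W$, and hence $\bbP$, is invariant under exchanging the colours.

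\begin{definition}
Two points are \emph{$x$-related} if they have the same sign in every solution. They are \emph{$y$-related} if they are $x$-related after the colours of all links are exchanged.
\end{definition}

The product of the signs at two points is a character of $V(\omega)$, so its average over $V(\omega)$ is $1$ if the points are $x$-related and $0$ otherwise. The Poisson expansion of $e^{-\beta H}$ therefore gives
\begin{equation}\label{eq:rep}
G(j,t)=\lim_{\beta\to\infty}\frac14\sum_{a,a'=1}^q\bbP\big[(0,a,0)\text{ and }(j,a',t)\text{ are $x$-related}\big],
\end{equation}
and by symmetry the same holds with $y$-related points.

\subsection{Finite energy}

\begin{lemma}\label{lem:FE}
Condition on all links outside a set $D$ of possible links.
\begin{itemize}
\item[(i)] The links in $D$ dominate the Poisson process with $\frac14$ times the intensity of $\bbQ$, and are dominated by the one with $4$ times that intensity.
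\item[(ii)] An event $E$ has conditional probability at most $e^{9|D|}\bbQ[E]^{1/2}$, where $\bbQ$ acts on the links in $D$.
\item[(iii)] For disjoint $D_1,\dots,D_k\subset D$, the conditional probability of seeing one link in each $D_i$ and no other link in $D$ is at least $e^{-4|D|}\prod_i(|D_i|/4)$.
\end{itemize}
The same holds if the links carry independent marks.
\end{lemma}

\begin{proof}
Adding a link multiplies $W$ by a factor in $[\frac14,4]$. Indeed, an $x$-link imposes one linear constraint, so it gives a factor $1$ or $\frac12$. A $y$-link does the same by symmetry, and a double link is a product of the two. The configurations with and without a given swap both arise by cutting two strands and imposing two constraints.

Part (i) is now the standard comparison of point processes by their Papangelou intensities~\cite{GK}. If $N$ is the number of links in $D$, the conditional density with respect to $\bbQ$ lies between $4^{-N}e^{-3|D|}$ and $4^Ne^{3|D|/4}$. The lower bound gives (iii), and the upper bound with the Cauchy--Schwarz inequality gives (ii).
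\end{proof}

\subsection{Boxes and local relations}

A \emph{box} is a product $I\times J$ of an interval of sites and an interval of times. Its links are those in $J$ with at least one end in $I$. A \emph{local solution} is a sign assignment on the box which obeys the links with both ends in $I$, may change freely at the $y$-links and $U$-links with only one end in $I$, and is otherwise constant on strands. Local solutions define the \emph{$x$-classes} of the box, and exchanging the colours defines its \emph{$y$-classes}.

The classes depend only on the links of the box. Points in the same $x$-class are $x$-related, and adding $x$-links can only merge $x$-classes. We say that the box \emph{$x$-joins} two sets of points if some $x$-class meets both, and similarly for $y$.

An \emph{arc} is a maximal path in the box that runs along strands and jumps to the other strand at each $U$-link, keeping its time direction at a swap and reversing it at a double link. Along an arc, a local solution can change sign only at $y$-links.

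\section{Redundant links and large classes}

Fix a box $I\times J$ and a subinterval $I^\circ\subset I$. The \emph{length} of a set of points is the Lebesgue measure of its part over $I^\circ\times J$. Let $\xi$ be the set of $x$-links and $y$-links of the box with both ends in $I^\circ$. The possible links of one colour in $\xi$ have mass
\[
\mu=q(|I^\circ|-1)|J|.
\]
Cut the arcs at all $x$-links and $y$-links that are not in $\xi$. The resulting paths that meet $I^\circ$ are called \emph{threads}; they do not depend on $\xi$. Finally, mark each link of $\xi$ as \emph{spare}, independently with probability $1/400$.

\begin{lemma}\label{lem:red}
There are absolute constants $\alpha_0,c,C>0$ with the following property. Let $E_x$ be the event that, after deleting the spare $x$-links, the possible $x$-links in $I^\circ\times J$ whose two ends lie in the same $x$-class have mass at least $\alpha_0\mu$. Define $E_y$ symmetrically. Condition on all links outside $\xi$, and suppose that the number $M$ of threads is at most $\mu/100$. Then $E_x\cup E_y$ has conditional probability at least $1-Ce^{-c\mu}$.
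\end{lemma}

\begin{proof}
Consider the sign assignments on the threads that obey the links of $\xi$ and are otherwise constant along threads. Let $d(\xi)$ be the dimension of this space, so $d(\emptyset)=M$. Call two points \emph{tied} if they agree in all these assignments. Tied points lie in the same $x$-class.

Let $\xi$ have $N_x$ and $N_y$ links of the two colours. Insert first the $y$-links, each of which raises $d$ by at most one. Then insert the $x$-links one by one. Each lowers $d$ by one, unless its ends are already tied, in which case we call it \emph{redundant}. The number $r_x$ of redundant links does not depend on the order, and
\[
d(\xi)\le M+N_y-N_x+r_x .
\]
The global solutions that equal $+1$ on all threads form a space $V_0$ that does not depend on $\xi$, and $|V_0|\le|V|\le2^{d(\xi)}|V_0|$. Viewing $W$ as a function of $\xi$, we obtain
\[
2^{-M-N_y}\le W(\xi)/W(\emptyset)\le2^{M-N_x+r_x}.
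\]
By colour symmetry, the ratio is also at most $2^{M-N_y+r_y}$, with $r_y$ defined analogously. Use the geometric mean of the two upper bounds. Since $N_x$ and $N_y$ are independent Poisson variables of mean $\mu$ under $\bbQ$, the conditional probability that $r_x,r_y\le\mu/20$ is at most
\[
2^{2M+\mu/20}\,\frac{\bbQ[2^{-(N_x+N_y)/2}]}{\bbQ[2^{-N_y}]}
=2^{2M+\mu/20}\,e^{-(3/2-\sqrt2)\mu}\le e^{-\mu/30}.
\]

It remains to bound the probability that $r_x>\mu/20$ while $E_x$ fails. By Lemma~\ref{lem:FE}(i), there are at most $\mu/40$ spare $x$-links, except with probability $e^{-c\mu}$. Deleting them leaves at least $\mu/40$ redundant links. Under $\bbQ$, condition on the $y$-links and let the non-spare $x$-links arrive at independent uniform instants in $[0,1]$. Redundant links arrive at a rate at most the mass of the currently tied pairs. This mass increases with each arrival, and it stays below $\alpha_0\mu$ if $E_x$ fails. The event in question thus has $\bbQ$-probability at most
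\[
\mathrm{Prob}[\mathrm{Poisson}(\alpha_0\mu)\ge\mu/40]\le(40e\alpha_0)^{\mu/40}.
\]
By Lemma~\ref{lem:FE}(ii), its conditional $\bbP$-probability is at most $e^{18\mu}(40e\alpha_0)^{\mu/80}$, which is at most $e^{-\mu}$ for $\alpha_0$ small.
\end{proof}

We will pass from many related pairs to one large class as follows.

\begin{lemma}\label{lem:large}
Suppose that $I^\circ\times J$ has at most $Kn$ strands and duration at most $K$. Suppose that it is partitioned into at most $Kn$ segments, each lying in one $x$-class and having at most one point at each time. If the number of simultaneous pairs of points in a common $x$-class has time integral at least $n^2/K$, then some $x$-class has length at least $c(K)n$.
\end{lemma}

\begin{proof}
The segments shorter than $\tau=1/(2K^3)$ contribute at most $K^2\tau n^2=n^2/(2K)$ to the integral. Hence at some time there are at least $n^2/(2K^2)$ such pairs on the longer segments. Some class then contains $n/(2K^3)$ distinct segments of length at least $\tau$.
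\end{proof}

\part{Gaplessness}

\section{Overview}

\subsection{Setup and local estimates}

We group the sites into consecutive \emph{units} of $b$ sites, and let $n=qb$ be the number of strands in a unit. A \emph{window} is a set of points in one unit at one time, and it contains two disjoint subsets called its \emph{$x$-pin} and \emph{$y$-pin}. The two cases of Theorem~\ref{thm:main} correspond to two ways of letting $n\to\infty$.
\begin{itemize}
\item[(A)] $\Delta$ is fixed and $q\to\infty$. We take $b=1$. A window consists of all $q$ points at its site, and the pins are the points with labels $1$ and $2$.
\item[(B)] $q$ is fixed and $\Delta\downarrow-1$, so that $\nu\to\infty$. We take $\ell=\lceil\sqrt\nu\rceil$ and $b=100\ell$. A window consists of the points at the central $50\ell$ sites of its unit. Each pin consists of the points with label $1$ at $\lceil n^{99/100}\rceil$ fixed consecutive sites.
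\end{itemize}

Let $m\ge4$ be an integer. Regard $\bbZ^2$ as the triangular lattice in which $v=(i,k)$ is adjacent to $(i-1,k+1)$, $(i,k+1)$, $(i+1,k)$ and the three opposite vertices. Put $o=4mi+2mk$. The \emph{core} of $v$ is the box with
\[
\text{units }o+1,\dots,o+4m-1\qquad\text{and times }[2km,(2k+1)m].
\]
The three edges just listed get one \emph{buffer} each. These are boxes of three units, centred at the units $o+m$, $o+3m$ and $o+4m$, respectively, with times $[(2k+1)m,(2k+2)m]$.

Each of these buffers has two windows. One is at the bottom of its first unit and also belongs to the core of $v$. The other is in its last unit, at the top for the first two buffers and at the bottom for the third, and also belongs to the core of the other endpoint of the edge. Thus each core has six windows. \emph{No link belongs to two different cores or buffers.}

Given $\delta>0$, a core is \emph{$x$-strong} if one of its $x$-classes has at least $\delta n$ points in each of its six windows. An \emph{$x$-terminal} is a subset of a window that is either the $x$-pin or has at least $\delta n$ points. We define $y$-strong cores and $y$-terminals similarly. A core is \emph{wired} if all points of its six $x$-pins lie in one $x$-class, and all points of its six $y$-pins lie in one $y$-class.

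\begin{proposition}[Local estimates]\label{prop:local}
In each of the limits \emph{(A)} and \emph{(B)}, there exist $m$ and $\delta,c>0$ such that the following hold for large $n$, with $\varepsilon=e^{-cn}$ and some $p=e^{-o(n)}$. The probabilities are conditional on all links outside the box in question, and the bounds are uniform in those links, in $L$ and in $\beta$.
\begin{itemize}
\item[(C1)] A core is $x$-strong or $y$-strong with probability at least $1-\varepsilon$.
\item[(C2)] Given a colour and a set of at least $\delta n$ points in each window of a buffer, the buffer joins the two sets in that colour with probability at least $1-\varepsilon$.
\item[(C3)] A core is wired with probability at least $p$.
\item[(C4)] Given at most three pairs of terminals of each colour in a buffer, the buffer joins every pair in its colour with probability at least $p$.
\end{itemize}
\end{proposition}

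\subsection{Outline for Theorem~\ref{thm:main}}

The local estimates are carried to all scales by the following result.

\begin{proposition}\label{prop:cross}
Suppose that \emph{(C1)--(C4)} hold with $7\varepsilon\le2^{-13}p^7$. Then there exist $c,C>0$ such that for all $N\ge C$ and $L\ge4CN$, some pair $(j,t)$ satisfies
\begin{equation}\label{eq:st}
cN\le|j|+t\le CN\qquad\text{and}\qquad G(j,t)\ge cN^{-2}.
\end{equation}
\end{proposition}

Let $\rho$ be the spectral measure defined by $A_L(t)=\int e^{-tE}\,d\rho(E)$. A standard use of the Lieb--Robinson bound, given in Appendix~\ref{app}, turns~\eqref{eq:st} into
\begin{equation}\label{eq:spec}
\int e^{-\tau^2E^2/2}\,d\rho(E)\ge c'N^{-2},\qquad\text{where }\tau=\frac{c'N}{\sqrt{\log N}},
\end{equation}
for some $c'>0$ and all large $N$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:local}, the hypothesis of Proposition~\ref{prop:cross} holds once $n$ is large. This defines $S_0(\Delta)$ and $\Delta_0(S)$. Since $e^{-u^2/2}\le e^{1/2-u}$, the bound~\eqref{eq:spec} gives $A_L(\tau)\ge cN^{-2}$. As $A_L$ is decreasing, this is the second claim.

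For the first, we may assume $\gamma_L>0$. The ground state is then unique, so $\langle S_0^x\rangle=0$ by rotation symmetry, and $\rho$ is supported in $[\gamma_L,\infty)$. Now~\eqref{eq:spec} gives $\tau\gamma_L\le C\sqrt{\log N}$, and we take $N$ of order $L$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inf}]
Along a convergent subsequence of states, the real-time autocorrelations converge by the Lieb--Robinson bound. Hence $\rho$ converges weakly to the spectral measure of $S_0^x\Omega$, where $\Omega$ is the GNS vector of the limit. This vector is orthogonal to $\Omega$ by rotation symmetry. By Theorem~\ref{thm:main}, the Laplace transform of its spectral measure does not decay exponentially.
\end{proof}

It remains to prove the two propositions. This is done in the next three sections.

\section{The crossing argument}

We prove Proposition~\ref{prop:cross}. Let $R=\{0,\dots,N\}^2$, a rhombus of the triangular lattice. Take $L$ and $\beta$ large enough to contain the cores and buffers within distance two of $R$.

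\subsection{Colouring the triangular lattice}

If a core is $x$-strong, choose by a fixed rule a class that witnesses this, and call its intersections with the six windows the \emph{$x$-ports} of the core. If the core is $y$-strong but not $x$-strong, define \emph{$y$-ports} in the same way. Otherwise it has no ports. A buffer is \emph{wired} if, in each colour, it joins its two pins of that colour, and joins each of these pins to the port in the other window whenever that port has the same colour.

Give each vertex seven independent fair coins: one for each incident edge, and one \emph{colour coin}. A vertex is \emph{special} if its core and its six buffers are wired and its six edge coins show heads. Colour a special vertex $x$ or $y$ according to its colour coin. Colour any other vertex by the colour of its ports, and by $x$ if it has none.

By planar duality for site colourings of the triangular lattice, $R$ is crossed either from left to right in colour $x$, or from bottom to top in colour $y$. One of these events has probability at least $\frac12$. We treat the first; the argument for the second is the same.

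\subsection{Removing the defects}

Call an edge \emph{broken} if its endpoints are not special, both have $x$-ports, and its buffer does not $x$-join the two ports. For $B\subset R$, define a subgraph $\Gamma_B$ of $R$ as follows.
\begin{itemize}
\item A vertex outside $B$ is present if it has colour $x$.
\item A vertex in $B$ is present if it is special or has $x$-ports.
\item An edge between present vertices is present, unless it is broken and has an endpoint in $B$.
\end{itemize}
Let $f(\Gamma)$ be the indicator that $\Gamma$ crosses $R$ from left to right. Our assumption is that $\bbP[f(\Gamma_\emptyset)=1]\ge\frac12$.

\begin{lemma}\label{lem:exchange}
For $v\in R\setminus B$, we have $\bbP[f(\Gamma_{B\cup\{v\}})=1]\ge\bbP[f(\Gamma_B)=1]$.
\end{lemma}

\begin{proof}
Condition on everything except the links in the core and the six buffers of $v$, the twelve edge coins on the edges at $v$, and the colour coin of $v$. For a neighbour $u$ of $v$, let $z_u$ be the indicator that the buffer of $uv$ is wired and the coin of $u$ on this edge shows heads.

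Away from $v$, the graphs $\Gamma_B$ and $\Gamma_{B\cup\{v\}}$ coincide. This common part depends on the unconditioned variables only through $z=(z_u)\in\{0,1\}^6$, since these variables affect other vertices and edges only by deciding which neighbours of $v$ are special. Let $f_-(z)$ be the value of $f$ on the common part. Let $f_+(z)$ be its value after adding $v$ with all edges to present neighbours. Both $f(\Gamma_B)$ and $f(\Gamma_{B\cup\{v\}})$ lie between $f_-(z)$ and $f_+(z)$. If $f_-=f_+$ identically, there is nothing to prove. Otherwise fix $z^*$ with $f_-(z^*)=0$ and $f_+(z^*)=1$.

We have $\Gamma_B\subset\Gamma_{B\cup\{v\}}$ unless $v$ has no ports or an edge at $v$ is broken. By (C1) and (C2), the conditional probability that $f$ decreases is therefore at most $7\varepsilon$.

On the other hand, $f$ increases if $v$ is special, its colour coin shows $y$, and $z=z^*$. This happens when the core and the six buffers of $v$ are wired and the thirteen coins take prescribed values. By (C3) and six applications of (C4), its conditional probability is at least $2^{-13}p^7\ge7\varepsilon$.
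\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cross}]
By Lemma~\ref{lem:exchange}, $\Gamma_R$ has a crossing with probability at least $\frac12$. Define the \emph{hub} of a vertex of $\Gamma_R$ as the union of its $x$-pins if it is special, and of its $x$-ports otherwise. All points of a hub are $x$-related. The hubs at the two ends of an edge of $\Gamma_R$ are also $x$-related: the buffer is wired if one end is special, and otherwise the edge is not broken.

By a union bound, there are vertices on opposite sides of $R$ whose hubs exist and are related with probability at least $\frac12(N+1)^{-2}$. Fix one window of each. Another union bound gives two deterministic points in these windows that are related with probability at least $\frac12n^{-2}(N+1)^{-2}$. Their space-time distance is of order $N$. Letting $\beta\to\infty$ along a subsequence on which the points stay the same, we obtain~\eqref{eq:st} from~\eqref{eq:rep}.
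\end{proof}

\section{Local estimates for large spin}

We prove Proposition~\ref{prop:local} in case (A), where $n=q$ and $\nu$ is fixed. In this section and the next, all probabilities are conditional on the links outside the box, and constants do not depend on $n$. An event is \emph{likely} if it has probability at least $1-e^{-cn}$ for large $n$.

Call a strand \emph{idle} if its only links in the box are $x$-links, so that it lies in one $x$-class. We use two observations. First, any given set of at least $cn$ strands is likely to contain $c'n$ idle ones. Indeed, by Lemma~\ref{lem:FE}(i) we may replace the $y$-links and $U$-links by a Poisson process. Its number of links is likely to be at most $Cn$. Given such a number, each strand is idle with probability bounded below and each link affects two strands, so McDiarmid's inequality applies.

Second, suppose that we are given a set of length at least $cn$ at one site, and $cn$ strands at a neighbouring site. Under a Poisson process of $x$-links of rate $c/n$, these strands are linked to the set independently, each with probability bounded below. Hence it is likely that $c'n$ of them are linked to it. We call this a \emph{spreading step}.

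\begin{proof}[Proof of (C1)]
Take $I^\circ=I$, so that $\mu=m(4m-2)n$. A thread that is not a closed loop ends at the top or bottom of the core, or at a link leaving $I$. By Lemma~\ref{lem:FE}(i), it is likely that there are at most $C(1+\nu)mn$ such threads, with $C$ absolute.

Closed loops occur only with double links. Reveal these links in time order. A new one closes a loop only if its two lower ends are already connected by an arc. At any time, the pairs so connected form a matching of the strands, so under $\bbQ$ loops are closed at a rate at most $\nu|I|$. Having $n$ loops therefore has $\bbQ$-probability at most $(C/n)^n$, and by Lemma~\ref{lem:FE}(ii) it is likely that there are fewer. Fixing $m=m(\nu)$ large, it is likely that $M\le\mu/100$.

By Lemma~\ref{lem:red} and symmetry, it suffices to show that it is likely that either $E_x$ fails or the core is $x$-strong. Reveal all links except the spare $x$-links. It is likely that they cut the strands into at most $Cn$ segments, and that every site has $cn$ idle strands. On $E_x$, Lemma~\ref{lem:large} gives a class of length at least $cn$, hence of length at least $c'n$ at some site. By Lemma~\ref{lem:FE}(i), the spare $x$-links dominate a union of $4m$ independent Poisson processes of rate $c/n$. Use one of them for each spreading step. It is then likely that the class absorbs $\delta n$ idle strands at every site of the core, for a suitable $\delta>0$. The core is then $x$-strong.
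\end{proof}

\begin{proof}[Proof of (C2)]
Take the colour to be $x$, and reveal the other links. It is likely that the two sets and the middle site each have $cn$ idle strands. Two spreading steps join them.
\end{proof}

\begin{proof}[Proof of (C3) and (C4)]
Require one $x$-link between the strands of label $1$ at each two consecutive sites of the box, and one $y$-link between those of label $2$. For each terminal that is not a pin, choose a strand through it with label greater than $2$, distinct for distinct terminals. Require one link of the terminal's colour from this strand to the strand of label $1$ or $2$, respectively, at the middle site. Forbid all other links on the strands used. This involves boundedly many strands, so by Lemma~\ref{lem:FE}(iii) it has probability at least $n^{-C}$. It produces all the required relations.
\end{proof}

\section{Local estimates near the ferromagnetic point}

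We turn to case (B). The $U$-links are swaps, $\ell^2/4\le\nu\le\ell^2$, and $n=100q\ell$. Throughout, $I\times J$ is a box of between $3$ and $4m-1$ units with $m/2\le|J|\le m$. We obtain $I^\circ$ from $I$ by removing $4\ell$ sites at each end. Constants may depend on $q$, and on $m$ once it has been fixed in Lemma~\ref{lem:collar}.

The box contains of order $n^3$ swaps, so Lemma~\ref{lem:FE} is too crude to control them. We first show that the law of the swaps in $I^\circ$ nevertheless has density at most $e^{Cn}$ with respect to $\bbQ$.

\subsection{Screening the boundary}

Cut the arcs at all $x$-links and $y$-links, and call the resulting paths \emph{pieces}.

\begin{lemma}\label{lem:dens}
Let $I'\subset I$ be an interval, and condition on all links except the swaps of the box with both ends in $I'$. Then the number $M'$ of pieces meeting $I'$ is determined, and the law of these swaps has density at most $2^{M'}$ with respect to $\bbQ$.
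\end{lemma}

\begin{proof}
The conditioned links determine the initial and final points of the pieces meeting $I'$. The remaining swaps only decide how these points are matched. If we give each of the $2M'$ points its own sign, the resulting solution space does not depend on the matching. We recover $V$ by imposing $M'$ equalities, so $W$ varies by a factor of at most $2^{M'}$.
\end{proof}

\begin{lemma}\label{lem:trav}
Label $w+1$ consecutive sites by $0,\dots,w$, in either direction. Let $X$ be the number of traversals by arcs from site $0$ to site $w$ during a time interval of length $\tau$. Then $X$ depends only on the swaps between these sites, and
\[
\bbQ[e^{\lambda X}]\le\exp(2q\nu\lambda^2\tau/w)\qquad\text{for }1\le\lambda\le w .
\]
\end{lemma}

\begin{proof}
Call a point red if the last visit of its arc to $\{0,w\}$ during the interval was at $0$. Let $r_j$ be the current number of red points at site $j$, so $r_0=q$ and $r_w=0$. Put $s=\lambda/w$ and $Y=\exp(\lambda X+s\sum_jjr_j)$, with $X$ counted up to the current time. Initially $Y=1$. Swaps between sites $j$ and $j+1$ multiply $Y$ by $e^{s}$ at rate $\frac\nu qr_j(q-r_{j+1})$, and by $e^{-s}$ at rate $\frac\nu qr_{j+1}(q-r_j)$. These rates have difference $\nu(r_j-r_{j+1})$ and sum at most $q\nu$. Summing over $j$, the drift of $Y$ is at most
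\[
q\nu\big(\sinh s+w(\cosh s-1)\big)Y\le(2q\nu\lambda^2/w)\,Y.
\]
Since $e^{\lambda X}\le Y$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:collar}
One can fix $m$ so that the following is likely: at most $Cn$ pieces meet $I^\circ$, and, if the box is a core, there are at most $\mu/100$ threads.
\end{lemma}

\begin{proof}
In this proof $C$ is absolute. Let $F$ be $q|I|$ plus twice the number of $x$-links and $y$-links of the box. It is likely that $F\le Cm^2n$. Fix an integer $\lambda\ge4$. Let $I_0=I$, and obtain $I_k$ from $I_{k-1}$ by removing $w_k=2^k\lambda$ sites at each end. Stop at the first $k=k^*$ with $w_k\ge\ell$; then $I^\circ\subset I_{k^*}$.

Let $s_k$ be the number of arcs that start at a side of the box and reach $I_k$. At most $s_k+F$ pieces meet $I_k$. By Lemma~\ref{lem:FE}(i), it is likely that $s_0\le16q\nu m$.

Condition as in Lemma~\ref{lem:dens} with $I'=I_{k-1}$, which determines $s_{k-1}$ and $F$. Each arc counted by $s_k$ traverses one of the two strips between the ends of $I_{k-1}$ and those of $I_k$. By Lemmas~\ref{lem:dens} and~\ref{lem:trav}, the conditional expectation of $e^{\lambda s_k}$ is at most $2^{s_{k-1}+F}\exp(4q\nu m\lambda2^{-k})$. Hence, except with probability $e^{-n}$,
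\[
s_k\le(s_{k-1}+F+n)/\lambda+4q\nu m2^{-k}.
\]
There are $O(\log n)$ steps. By induction, it is likely that $s_k\le2(F+n)/\lambda+16q\nu m2^{-k}$ for all $k\le k^*$. Since $2^{-k^*}\le\lambda/\ell$, this gives
\[
s_{k^*}\le Cm^2n/\lambda+\lambda mn,
\]
and the first claim follows.

A thread starts at the bottom, at a side, or at a coloured link outside $\xi$. It is likely that there are at most $Cmn$ such links, and then $M\le s_{k^*}+Cmn$. For a core, $\mu\ge3m^2n$. We choose first $\lambda$ and then $m$ large.
\end{proof}

\subsection{Mixing and persistence}

For a set $A$ of pieces and $1\le d\le\ell$, let $\sfK_d(A)$ be $1/q$ times the time integral of the number of simultaneous pairs of points in $I^\circ$, at distance $d$, with exactly one point in $A$. Fix $\eta=\alpha_0/2$.

\begin{lemma}[Mixing]\label{lem:mix}
It is likely that, for all $A$ and all $d\le\ell$,
\[
\sfK_d(A)\le(1+\eta)\sfK_1(A)+Cd^2/\ell .
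\]
\end{lemma}

\begin{proof}
Condition as in Lemma~\ref{lem:dens} with $I'=I^\circ$. We may assume $M'\le Cn$. Give the $M'$ pieces independent uniform signs, encoding a uniformly random $A$. Store the signs of the pieces not currently in $I^\circ$ in auxiliary slots. A piece enters or leaves $I^\circ$, or begins or ends there, only at a conditioned link and in exchange for another piece. The conditioned links also determine when and where a piece that has left returns. Thus, under $\bbQ$, the signs form a Markov process on $\{\pm1\}^{M'}$, started from the uniform measure, with generator
\[
\calL=\frac\nu q\sum_e(T_e-1),
\]
interrupted by deterministic permutations of the coordinates. Here $e$ runs over the pairs of strands at neighbouring sites of $I^\circ$, and $T_e$ exchanges their signs.

Let $D_d$ be $1/q$ times the number of pairs at distance $d$ in $I^\circ$ with different signs, so that $\sfK_d(A)=\int_JD_d\,dt$. Consider strands $u=(j,a)$, $u'=(j+1,a')$ and $u''=(j+d,a')$. Let $\chi'$ and $\chi''$ be the indicators that $u$ disagrees with $u'$ and with $u''$. Let $T'$ exchange $u'$ and $u''$; it is a product of the $T_e$ along the strands of label $a'$ between them, each used at most twice. For any $g$, in $L^2$ of the uniform measure,
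\[
\|\chi''g\|=\|\chi'T'g\|\le\|\chi'g\|+2\sum_{e\text{ between }u',u''}\|g-T_eg\| .
\]
Squaring gives $\|\chi''g\|^2\le(1+\eta)\|\chi'g\|^2+(8d/\eta)\sum_e\|g-T_eg\|^2$, with the same range of $e$. We sum over $j,a,a'$ and divide by $q$. Each $e$ occurs at most $qd$ times, so we obtain the operator inequality
\[
\lambda_d\big(D_d-(1+\eta)D_1\big)\le-\calL,\qquad\lambda_d=\frac{\eta\nu}{16qd^2}.
\]
The permutations act unitarily. By the Feynman--Kac formula, $\exp(\lambda_d[\sfK_d(A)-(1+\eta)\sfK_1(A)])$ thus has mean at most $1$ under $\bbQ$ and uniform $A$. By Lemma~\ref{lem:dens}, its sum over all $A$ has conditional $\bbP$-expectation at most $4^{M'}$. Markov's inequality and a union bound over $d$ give the claim, since $n/\lambda_d\le Cd^2/\ell$.
\end{proof}

Let $I^{\circ\circ}$ be $I^\circ$ with $\ell$ further sites removed at each end. The windows lie over $I^{\circ\circ}$.

\begin{lemma}[Persistence]\label{lem:pers}
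Let $\frac12n^{-1/100}\le\alpha\le\frac14$. One can divide $J$ into equal intervals of length $\theta\ge c\alpha^2$ so that the following holds with probability at least $1-e^{-c\alpha n}$. For each interval and each of its endpoints $t$, all but $\alpha n$ of the points over $I^{\circ\circ}$ at time $t$ lie on pieces that last through the interval and stay in $I^\circ$ during it.
\end{lemma}

\begin{proof}
The arc of an exceptional point either meets a coloured link during the interval, or traverses one of the two strips between the ends of $I^{\circ\circ}$ and $I^\circ$. Take $\theta$ between $\alpha^2/(2K^2)$ and $\alpha^2/K^2$, with $K$ a large constant. By Lemma~\ref{lem:FE}(i), the interval contains at most $\alpha n/4$ coloured links, except with probability $e^{-c\alpha n}$. For the traversals, use Lemmas~\ref{lem:dens} and~\ref{lem:trav} with $I'=I^\circ$ and $\lambda=K/\alpha\le\ell$. On the event $M'\le Cn$, the probability of more than $\alpha n/4$ traversals of a given strip in a given direction is at most
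\[
\exp(Cn-Kn/4+2n)\le e^{-n}.
\]
A union bound over the intervals, strips and directions concludes the proof.
\end{proof}

\subsection{Expansion}

Cut the arcs at the $y$-links only, and call the resulting paths that meet $I^\circ$ \emph{fibres}. Each fibre is a union of pieces, lies in one $x$-class, and has length at most $m$. The \emph{contact} between two disjoint sets of fibres is the mass of the possible $x$-links between them in $I^\circ\times J$. The contact of a set $A$ with its complement is $\sfK_1(A)$, which is at most twice the length of $A$.

\begin{lemma}\label{lem:exp}
Let $\alpha$ and $\theta$ be as in Lemma~\ref{lem:pers}. With probability at least $1-e^{-c\alpha n}$:
\begin{itemize}
\item[(E1)] there are at most $Cn$ fibres;
\item[(E2)] the fibres through any set of at least $2\alpha n$ points over $I^{\circ\circ}$, all at the top or all at the bottom of the box, have total length at least $\alpha\theta n$;
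\item[(E3)] if $n^{-1/25}\le\zeta\le\theta$, and a set $A$ of fibres and its complement both have length at least $\zeta n$, then $\sfK_1(A)\ge c\zeta^2n$.
\end{itemize}
\end{lemma}

\begin{proof}
Work on the events of Lemmas~\ref{lem:collar}--\ref{lem:pers}. Then (E1) and (E2) are immediate. For (E3), let $a(t)$ be the fraction of the points over $I^\circ$ at time $t$ that lie in $A$. We claim that
\begin{equation}\label{eq:min}
\int_J\min\{a(t),1-a(t)\}\,dt\ge c\zeta .
\end{equation}
This follows from the length assumptions if $a\le\frac34$ throughout or $a\ge\frac14$ throughout. Otherwise we use persistence: on each interval of length $\theta$, the function $a$ stays within $(\alpha n+2q\ell)/(q|I^\circ|)<\frac1{10}$ of its value at either endpoint. It therefore lies in $[0.3,0.7]$ on a whole interval, and~\eqref{eq:min} follows from $\theta\ge\zeta$.

Let $d=\lfloor c_0\zeta\ell\rfloor$ with $c_0$ small, and split $I^\circ$ into consecutive intervals of between $d/4$ and $d/2$ sites. Let $a_i$ be the fraction of $A$ in the $i$th interval at time $t$. Then
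\[
\sum_i\big[a_i(1-a_{i+1})+a_{i+1}(1-a_i)\big]\ge\tfrac12\min\{a(t),1-a(t)\}.
\]
Indeed, if all $a_i\le\frac12$, use an index with $a_i\ge a(t)$. The case where all $a_i\ge\frac12$ is symmetric, and otherwise some term is at least $\frac14$. Points in consecutive intervals are within distance $d$, so~\eqref{eq:min} gives $\sum_{d'\le d}\sfK_{d'}(A)\ge cd^2\zeta$. By Lemma~\ref{lem:mix}, $2\sfK_1(A)\ge cd\zeta-Cd^2/\ell$, which proves (E3) for $c_0$ small.
\end{proof}

Properties (E1)--(E3) do not depend on the $x$-links. They imply the same properties for the whole arcs meeting $I^\circ$, and those depend only on the swaps. The next lemma applies to fibres and to arcs alike.

\begin{lemma}\label{lem:layers}
Assume \emph{(E1)} and \emph{(E3)}, and let $n^{-1/25}\le\zeta\le\theta$. Let $A$ and $B$ be sets of fibres of length at least $3\zeta n$, and let $Z$ be a set of at most $\sqrt n$ fibres. There are disjoint layers $A_0\subset A$, $A_1,\dots,A_k$ of fibres outside $Z$, with $k\le C\zeta^{-2}$, such that each fibre in $A_i$, $i\ge1$, has contact at least $c\zeta^2$ with $A_0\cup\dots\cup A_{i-1}$, and the layers contain a part of $B$ of length at least $\zeta n$.
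\end{lemma}

\begin{proof}
Start from $A_0=A\setminus Z$. Let each new layer consist of all remaining fibres outside $Z$ having contact at least $c'\zeta^2$ with the previous layers. As long as the complement of the layers has length at least $\zeta n$, its contact with them is at least $c\zeta^2n$. For $c'$ small and $n$ large, $Z$ and the fibres of contact below $c'\zeta^2$ account for at most half of this. The new layer thus has length at least $c\zeta^2n/4$. After at most $C\zeta^{-2}$ steps, the complement has length less than $\zeta n$.
\end{proof}

\begin{corollary}\label{cor:join}
Let $A$ and $B$ be as above, with $\zeta$ independent of $n$. A Poisson process of $x$-links in $I^\circ\times J$ of any fixed positive rate is likely to connect a fibre of $A$ to a fibre of $B$.
\end{corollary}

\begin{proof}
Take $Z=\emptyset$. There are boundedly many layers, so one of them contains $cn$ fibres of $B$. Suppose that we have found a set $B'\subset A_i$ of $cn$ fibres connected to $B$, where $i\ge1$. The fibres of the lower layers are linked to $B'$ independently. Since contacts are at most $2m$, each is linked with probability at least a constant times its contact with $B'$, and these contacts sum to at least $c\zeta^2|B'|$. It is therefore likely that $c'n$ fibres in a single lower layer are linked to $B'$. We repeat from this set, which examines new links only, until we reach $A_0$.
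\end{proof}

\subsection{Proof of Proposition~\ref{prop:local} in case (B)}

\begin{proof}[Proof of (C1)]
By Lemmas~\ref{lem:collar} and~\ref{lem:red}, $E_x\cup E_y$ is likely. Suppose that $E_x$ and the event of Lemma~\ref{lem:mix} occur, and consider the $x$-classes after deleting the spare $x$-links. Let $u_d$ be $1/q$ times the time integral of the number of pairs in $I^\circ$, at distance $d$, that lie in different classes. If $A$ contains each class independently with probability $\frac12$, the mean of $\sfK_d(A)$ is $u_d/2$. Hence
\[
u_d\le(1+\eta)(1-\alpha_0)\mu+Cd^2/\ell\le(1-\alpha_0/2)\mu+Cd^2/\ell .
\]
The corresponding quantity for all pairs at distance $d$ is at least $\mu-qdm$. The pairs in a common class thus contribute at least $\alpha_0\mu/4$ for each $d\le c\ell$. Summing over these $d$ and applying Lemma~\ref{lem:large} to the fibres, we find a class of length at least $c_1n$.

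Now reveal all links except the spare $x$-links. We may assume that such a class exists and that (E1)--(E3) hold with $\alpha=\frac18$. Put $\zeta=\frac13\min\{c_1,\alpha\theta\}$. By (E2), Lemma~\ref{lem:FE}(i) and Corollary~\ref{cor:join}, the spare $x$-links connect the class to any given set of at least $n/4$ points in a window, except with probability $e^{-c_2n}$.

A window has $n/2$ points. Choose $\delta\in(0,\frac14)$ so small that it has at most $e^{c_2n/2}$ subsets of fewer than $\delta n$ points. By a union bound, it is likely that in each of the six windows the enlarged class meets the complement of every such subset. The core is then $x$-strong. The case of $E_y$ is symmetric.
\end{proof}

\begin{proof}[Proof of (C2)]
Take the colour to be $x$, and reveal the other links. It is likely that (E1)--(E3) hold with $\alpha=\delta/2$. Now apply Lemma~\ref{lem:FE}(i) and Corollary~\ref{cor:join} with $\zeta=\alpha\theta/3$.
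\end{proof}

\begin{proof}[Proof of (C3) and (C4)]
We prove a statement that contains (C4). Consider at most ten pairs of sets, with a colour assigned to each pair. Suppose that each set has at least $n^{99/100}$ points over $I^{\circ\circ}$, all at the top or all at the bottom of the box. We claim that the box joins every pair in its colour with probability $e^{-o(n)}$.

Reveal the swaps. With probability at least $\frac12$, the arcs satisfy (E1)--(E3) with $\alpha=\frac12n^{-1/100}$. Take $\zeta=n^{-1/25}$, so that $\alpha\theta\ge cn^{-3/100}\ge3\zeta$ for large $n$. Treat the pairs in turn, letting $Z$ be the set of arcs used so far. By Lemma~\ref{lem:layers} and (E1), each arc in a layer $A_i$, $i\ge1$, has contact at least $c\zeta^2/n\ge n^{-2}$ with some arc in a lower layer. The pair is therefore connected by a chain of at most $Cn^{2/25}$ distinct arcs outside $Z$, in which consecutive arcs have contact at least $n^{-2}$. In particular, $|Z|\le\sqrt n$ throughout.

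Require one link of the assigned colour between consecutive arcs of each chain, and no other coloured link on these arcs. This joins all the pairs. By Lemma~\ref{lem:FE}(iii), it has probability at least $\exp(-Cn^{2/25}\log n)$, which proves the claim.

For (C3), split off time layers of duration $1/\nu$ at the top and bottom of the core. In these layers, require one link of the pin's colour between consecutive strands of each pin, and no other link on these strands. By Lemma~\ref{lem:FE}(iii), this has probability at least $\exp(-Cn^{99/100}\log n)$. It puts each pin in a single class, together with its copy on the boundary of the remaining box. Apply the claim to that box, joining one copy of each colour to the other five. The core is then wired.
\end{proof}

This completes the proof of Proposition~\ref{prop:local}, and hence of Theorem~\ref{thm:main}.

\appendix

\section{From space-time correlations to the spectrum}\label{app}

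We deduce~\eqref{eq:spec} from~\eqref{eq:st} by the Gaussian filtering used for exponential clustering in~\cite{HK,NS}. Write $G(j,t)=\int e^{-tE}\,d\rho_j(E)$, so that $\rho_0=\rho$. The measure $\rho_j$ is real, since $H$ and $S^x$ are real in our basis. By the Cauchy--Schwarz inequality and translation invariance, $|\int\varphi\,d\rho_j|\le\int|\varphi|\,d\rho$. Let $1\le\tau\le N$. We show that
\begin{equation}\label{eq:filter}
G(j,t)\le2\int e^{-\tau^2E^2/2}\,d\rho(E)+Ce^{-cN^2/\tau^2}+Ce^{-cN}
\end{equation}
for $(j,t)$ as in~\eqref{eq:st}. Taking $\tau=c'N/\sqrt{\log N}$ with $c'$ small then gives~\eqref{eq:spec}.

If $t\ge cN$, then~\eqref{eq:filter} follows from $e^{-tE}\le e^{-\tau^2E^2/2}+e^{-2t^2/\tau^2}$, which is checked separately for $E$ below and above $2t/\tau^2$.

Otherwise $|j|\ge cN$. With $\Phi$ the standard normal distribution function, put
\[
h(E)=e^{-tE}\Phi(\tau E-t/\tau)-e^{tE}\Phi(-\tau E-t/\tau)
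=\frac2\pi e^{-t^2/(2\tau^2)}\int_0^\infty\frac{s\,e^{-s^2/(2\tau^2)}}{s^2+t^2}\sin(sE)\,ds .
\]
Both expressions equal $e^{-t^2/(2\tau^2)}$ times the convolution of $\mathrm{sign}(E)e^{-t|E|}$ with the centred Gaussian of variance $\tau^{-2}$. Using $\Phi(-u)\le\frac12e^{-u^2/2}$ for $u\ge0$, and $e^{-tE}\le e^{-\tau^2E^2}$ for $E\le t/\tau^2$, we find
\[
0\le e^{-tE}-h(E)\le2e^{-\tau^2E^2/2}\qquad\text{for all }E\ge0.
\]
Finally, the Lieb--Robinson bound~\cite{LR,NS} provides constants $C$ and $v$, independent of $L$, such that for $s\ge0$ and $0<|j|\le L/2$,
\[
2\Big|\int\sin(sE)\,d\rho_j(E)\Big|\le\big\|[e^{isH}S_0^xe^{-isH},S_j^x]\big\|\le C\min\{1,(e^{vs}-1)e^{-|j|}\}.
\]
Splitting the integral over $s$ at $|j|/(2v)$ gives $|\int h\,d\rho_j|\le Ce^{-cN}+Ce^{-cN^2/\tau^2}$. This proves~\eqref{eq:filter}.

\end{document}
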